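\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\Var{\operatorname{Var}}
\newcommand\Cov{\operatorname{Cov}}
\newcommand\dist{\operatorname{dist}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\CN{\mathcal N}
\newcommand\CC{\mathcal C}
\newcommand\CG{\mathcal G}
\newcommand\CD{\mathcal D}
\newcommand\CE{\mathcal E}
\newcommand\eps{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{condition}{Condition}
\numberwithin{equation}{section}

\begin{document}

\title[Complex zeros of random Weyl series]{Random Weyl series: hyperuniformity and Gaussian fluctuations of the complex zeros for general coefficients}
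\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the complex zeros of $\sum_k\xi_kz^k/\sqrt{k!}$, where the $\xi_k$ are iid with finite moments of all orders, for instance random signs. We prove that the number of zeros in a dilated domain $R\Omega$ has variance asymptotic to an explicit multiple of $R$, that smooth linear statistics have variance asymptotic to an explicit multiple of $R^{-2}$, and that both are asymptotically normal. This extends the Gaussian theorems of Forrester--Honner, Sodin--Tsirelson and Nazarov--Sodin. The constants contain the fourth cumulant of the coefficients. For a domain, this term vanishes unless the boundary runs along a circle centered at the origin. The same results hold for Weyl polynomials in the bulk. The proof rests on an Edgeworth expansion of arbitrary order that is valid for discrete coefficients.
\end{abstract}

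\maketitle

\noindent\textbf{Keywords.} Edgeworth expansion, random entire functions, complex zeros, hyperuniformity, universality

\section{Introduction}

The zeros of a random analytic function repel one another, and their number in a large region can fluctuate far less than it would for independent points. For Gaussian coefficients this effect is understood in detail. For other coefficients the density and the local correlations of the zeros are known to be universal, but those results are too coarse to detect the fluctuations.

The basic model is the \emph{Weyl series}
\[
F(z)=\sum_{k\ge0}\xi_k\frac{z^k}{\sqrt{k!}},
\]
where the $\xi_k$ are iid copies of a random variable $\xi$. Let $\CN(h)=\sum_{F(z)=0}h(z)$, counted with multiplicity. We write $\CN(\Omega)=\CN(1_\Omega)$ and $h_R(z)=h(z/R)$. An index $G$ means that $\xi$ is replaced by a standard complex Gaussian $\xi_G$. A set $\Omega$ is \emph{regular} if it is a finite union of bounded domains with disjoint closures, each bounded by finitely many disjoint piecewise smooth Jordan curves without cusps. Its perimeter is $|\partial\Omega|$.

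Forrester and Honner \cite{FH} found the variance in the Gaussian case. Sodin and Tsirelson \cite{ST} proved asymptotic normality for smooth statistics. Nazarov and Sodin \cite{NS} gave an exact formula for the variance and extended normality to rough statistics. We record what they proved.

\begin{theorem}[\cite{FH,ST,NS}]\label{thm:gauss}
For $b\in L^1\cap L^2$ we have $\Var\CN_G(b)\le C\|b\|_2^2$. For nonzero real $h\in C_c^2(\C)$ and regular $\Omega$, as $R\to\infty$,
\[
\Var\CN_G(h_R)\sim\frac{\zeta(3)}{16\pi R^2}\|\Delta h\|_2^2,\qquad
\Var\CN_G(R\Omega)\sim\frac{\zeta(3/2)}{8\pi^{3/2}}\,|\partial\Omega|\,R,
\]
and both statistics are asymptotically normal.
\end{theorem}

(The references treat connected $\Omega$. The counts in different components of $R\Omega$ have exponentially small covariance.) The variance thus grows like the perimeter and not like the area, a property known as \emph{hyperuniformity}. Other Gaussian models are treated in \cite{SZ,KN}.

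Entire functions with random signs go back to Littlewood and Offord \cite{LO}. For these, Nazarov, Nishry and Sodin \cite{NNS} obtained almost sure asymptotics for the counting function. In our model their error term is $O(R^{1+\eps})$, outside an exceptional set of radii. For general coefficients, Kabluchko and Zaporozhets \cite{KZ} found the limiting density of the zeros. Tao and Vu \cite{TV} and Nguyen and Vu \cite{NV} proved local universality. We are not aware of any discrete law for which even the order of $\Var\CN(R\Omega)$ was known.

More is known about \emph{real} zeros. Bally, Caramellino and Poly \cite{BCP} discovered that for trigonometric polynomials the variance depends on the fourth moment. Do, Nguyen and Nguyen \cite{DNN} extended this to discrete coefficients, and their method is our starting point. For the real zeros of Weyl polynomials, Aguirre, Nguyen and Wang \cite{ANW} obtained the expectation and the variance, and Aguirre and Nguyen \cite{AN} proved a central limit theorem. Radial statistics of Kac polynomials, whose zeros cluster on a circle, are studied in \cite{Kaw}.

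Here we extend the variance asymptotics and the central limit theorems of Theorem \ref{thm:gauss} to the following coefficients.

\begin{condition}\label{cond:xi}
We have $\E\xi=0$, $\E|\xi|^2=1$, and all moments of $\xi$ are finite. Moreover, either \textup{(C)} $\E\xi^2=0$, or \textup{(R)} $\xi$ is real.
\end{condition}

Put
\[
\beta=\E\xi^2\in\{0,1\},\qquad \nu=1+\beta,\qquad \kappa=\E|\xi|^4-2-\beta .
\]
Thus $\kappa$ is the fourth cumulant, and $\kappa\ge-\nu$. In case (R) the zeros are symmetric about the real axis, so we use symmetric sets.

\begin{condition}\label{cond:Omega}
The set $\Omega$ is regular. In case \textup{(R)} it is invariant under conjugation, and its boundary meets $\R$ only at finitely many points, transversally.
\end{condition}

Orient $\partial\Omega$ positively, and for $\rho>0$ let
\[
j_\Omega(\rho)=\frac1{2\pi}\int_{\partial\Omega\cap\{|z|=\rho\}}d\arg z .
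\]
This is the signed fraction of the circle $|z|=\rho$ that lies on $\partial\Omega$. We have $|j_\Omega|\le1$ and $\sum_\rho\rho|j_\Omega(\rho)|\le|\partial\Omega|/2\pi$.

\begin{theorem}[main theorem]\label{thm:main}
Under Conditions \ref{cond:xi} and \ref{cond:Omega},
\[
\lim_{R\to\infty}\frac{\Var\CN(R\Omega)}{R}
=\frac1{4\sqrt\pi}\Big(\nu\,\zeta(3/2)\frac{|\partial\Omega|}{2\pi}+\kappa\sum_{\rho>0}\rho\,j_\Omega(\rho)^2\Big)>0,
\]
and
\[
\frac{\CN(R\Omega)-\E\CN(R\Omega)}{\sqrt{\Var\CN(R\Omega)}}\xrightarrow{d}\mathbf N(0,1).
\]
\end{theorem}

For the unit disc the limit is $(\nu\zeta(3/2)+\kappa)/(4\sqrt\pi)$. In particular, for Rademacher coefficients
\[
\Var\CN(\{|z|<R\})\sim\frac{\zeta(3/2)-1}{2\sqrt\pi}\,R\approx0.4548\,R,
\]
compared with $0.7369\,R$ for real Gaussian ones. In case (R), a regular set whose closure lies in the upper half-plane obeys the formula with $\nu=1$. To see this, apply the theorem to the union of the set and its reflection.

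For smooth statistics, let $b_{\rm rad}$ denote the average of $b$ over rotations about the origin.

\begin{theorem}\label{thm:smooth}
Assume Condition \ref{cond:xi}. Let $h\in C_c^2(\C)$ be real and nonzero, with $h(\bar z)=h(z)$ in case \textup{(R)}. Then
\[
\lim_{R\to\infty}R^2\Var\CN(h_R)=\frac{\nu\,\zeta(3)\|\Delta h\|_2^2+\kappa\|(\Delta h)_{\rm rad}\|_2^2}{16\pi}>0,
\]
and $\CN(h_R)$, centered and divided by its standard deviation, converges in distribution to $\mathbf N(0,1)$.
\end{theorem}

\begin{cor}\label{cor:poly}
Both theorems hold for the zeros of the Weyl polynomial $\sum_{k\le n}\xi_kz^k/\sqrt{k!}$ with $R=\sqrt n$, provided that the closure of $\Omega$, or the support of $h$, lies in the open unit disc. \textup(The zero polynomial is assigned no zeros.\textup)
\end{cor}

So the order of the fluctuations and their Gaussian shape are universal, while the constant depends on the geometry. For a polygon, or a disc that is not centered at the origin, the limit is the same as for Gaussian coefficients of the same type. For a centered disc it is not, unless $\kappa=0$. A fourth-cumulant term also occurs for the eigenvalues of iid matrices \cite{CES}. We have not tried to minimize the number of moments.

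\section{Our methods}

We follow the scheme of \cite{DNN}. Away from a set of resonant pairs of points, we bound the characteristic function at frequencies of arbitrary polynomial size. This gives an Edgeworth expansion without any smoothness of $\xi$. The resonant pairs are few, and local universality with a small power saving is enough for them.

We add two things to this scheme. First, we carry the expansion to arbitrary order and keep control of its derivatives in the two points, so that no Kac--Rice formula is needed. Second, we apply the resulting variance comparison to \emph{differences} of statistics. This reduces the central limit theorem to smooth functionals of the coefficients.

Write
\[
e_k(z)=e^{-|z|^2/2}\frac{z^k}{\sqrt{k!}},\qquad p_k=|e_k|^2,\qquad S=\sum_k\xi_ke_k,\qquad U=\log|S|.
\]
The $p_k(z)$ are the Poisson weights of mean $|z|^2$, and $\int e_k\bar e_l=\pi\delta_{kl}$. Also
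\begin{equation}\label{eq:cov}
|\E S(z)\overline{S(w)}|=e^{-|z-w|^2/2},\qquad|\E S(z)S(w)|=\beta e^{-|z-\bar w|^2/2}.
\end{equation}

Stirling's formula and the inequality $t\log t-t+1\ge(\sqrt t-1)^2$ give $p_k(z)\ll(1+\sqrt k)^{-1}e^{-(\sqrt k-|z|)^2}$. Stirling's formula also gives $p_k(z)\asymp1/|z|$ when $|z|\ge1$ and $|k-|z|^2|\le1$. Direct differentiation gives
\[
|\nabla p_k|=\frac{2|k-|z|^2|}{|z|}\,p_k,\qquad\Delta p_k=4\Big(\frac{(k-|z|^2)^2}{|z|^2}-1\Big)p_k .
\]
Hence, with $\omega_k(z)=(1+|z|)^{-1}e^{-(\sqrt k-|z|)^2/4}$,
\begin{equation}\label{eq:w}
|e_k|\ll(1+|z|)^{1/2}\omega_k,\quad p_k+|\nabla p_k|+|\Delta p_k|\ll\omega_k,\quad\sum_k\omega_k\ll1,\quad\int\omega_k\ll1 .
\end{equation}
In particular $\sum_k|e_k|^j\ll(1+|z|)^{1-j/2}$ for $j\ge1$. By Schur's test,
\begin{equation}\label{eq:schur}
\sum_k\Big(\int|b|\omega_k\Big)^2\ll\|b\|_2^2,\qquad\Big\|\sum_k|y_k|\omega_k\Big\|_2^2\ll\sum_k|y_k|^2 .
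\end{equation}

\subsection{Small ball estimates and characteristic functions}
Fix $\tau=10^{-4}$. Let $\CG=\{|z|\ge2\}$ in case (C), and $\CG=\{|z|\ge2,\ \Im z\ge|z|^{3\tau}\}$ in case (R). For a pair $(z,w)$ we write $r=\max(|z|,|w|)$. The pair is \emph{close} if $\big||z|-|w|\big|\le2r^\tau$.

\begin{condition}\label{cond:res}
The pair $(z,w)$ is \emph{$\ell$-nonresonant} if it is close and
\[
\dist(j\arg z+j'\arg w,\,2\pi\Z)\ge r^{-1+3\tau}
\]
for all integers $j,j'$, not both zero, with $|j|,|j'|\le\ell$.
\end{condition}

For $u,v\in\C$ let $\chi_{z,w}(u,v)=\E e^{i\Re(uS(z)+vS(w))}$ and $\chi_z(u)=\E e^{i\Re(uS(z))}$.

\begin{theorem}\label{thm:fourier}
Let $A\ge1$ be given. The following hold for large $r$.
\begin{enumerate}
\item[(i)] If $z\in\CG$, $r=|z|$ and $|u|\le r^A$, then $|\chi_z(u)|\le\exp(-c\min(|u|^2,r^{2\tau}))$.
\item[(ii)] If $(z,w)$ is $2$-nonresonant and $r^{2\tau}\le|u|+|v|\le r^A$, then $|\chi_{z,w}(u,v)|\le\exp(-cr^{2\tau})$.
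\end{enumerate}
\end{theorem}

The corresponding bound in \cite{DNN} is proved by a differencing argument. Here the decay of the weights allows a shorter proof, given in Section \ref{sec:fourier}. Esseen's inequality $\P(|S(z)|\le\delta)\ll\delta^2\int_{|u|\le1/\delta}|\chi_z|$ and part (i) yield
\begin{equation}\label{eq:ball}
\P(|S(z)|\le\delta)\ll_A\delta^2\qquad(z\in\CG,\ \delta\ge|z|^{-A}).
\end{equation}

\subsection{Edgeworth expansion}
A real radial function $\phi$ on $\C\setminus\{0\}$ is \emph{admissible} if it is smooth and $|\nabla^j\phi(x)|\ll_j|x|^{-j}(1+|\log|x||)$ for all $j\ge0$. Put
\[
\CC_\phi(z,w)=\Cov\big(\phi(S(z)),\phi(S(w))\big),\qquad\lambda(\phi)=\E\,\phi(\xi_G)(|\xi_G|^2-1),
\]
\[
m(z,w)=\sum_kp_k(z)p_k(w).
\]
The main example is $\phi=\log|\cdot|$, for which $\lambda(\phi)=1/2$.

\begin{prop}\label{prop:two}
For each $A\ge1$ there is $\ell=\ell(A)$ such that the following hold for admissible $\phi$ and large $r$.
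\begin{enumerate}
\item[(a)] If $|z|,|w|\ge1$ and $\big||z|-|w|\big|\ge r^\tau/2$, then $\CC_\phi(z,w)=O(r^{-A})$.
\item[(b)] If $z,w\in\CG$ form a close pair, then $\CC_\phi(z,w)=\CC^G_\phi(z,w)+O(r^{-1/25})$.
\item[(c)] If in addition $(z,w)$ is $\ell$-nonresonant, then
\[
\CC_\phi(z,w)=\kappa\lambda(\phi)^2m(z,w)+E(z,w)+O(r^{-A}).
\]
Here $E$ is a smooth function on $\C^2$, depending on $A$, $\phi$ and the law of $\xi$, with $|E|+|\Delta_z\Delta_wE|\ll r^{-2}$ at close pairs.
\end{enumerate}
\end{prop}

The main term in (c) has size $1/r$, and it does not decay as $w$ moves around the circle through $z$. This is the source of the terms with $\kappa$.

\subsection{The Poincar\'e--Lelong formula and proof conclusion}
For $b\in C_c^2$ we have
\begin{equation}\label{eq:PL}
\CN(b)=\frac1\pi\int b+\frac1{2\pi}\int U\Delta b .
\end{equation}
We therefore study $X(\phi,f)=\int\phi(S(z))f(z)\,dz$. A \emph{weight of size $W$} is a family of real measurable functions $f=f_R$, bounded uniformly in $R$ and invariant under conjugation in case (R), of one of two kinds:
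\begin{itemize}
\item $f$ is supported in a disc $B(0,CR)$, and $W=R^2$;
\item $f$ is supported within distance $1$ of $\partial(R\Omega)$, with $\Omega$ as in Condition \ref{cond:Omega}, and $W=R$.
\end{itemize}

\begin{prop}\label{prop:var}
For admissible $\phi$ and a weight $f$ of size $W$,
\[
\Var X(\phi,f)=\nu\Var X_G(\phi,f)+\kappa\lambda(\phi)^2\sum_k\Big(\int fp_k\Big)^2+o(W).
\]
\end{prop}

For $0<\eps\le1$, let $h^\eps$ be the convolution of $1_{R\Omega}$ with a standard radial mollifier supported in $B(0,\eps)$.

\begin{prop}\label{prop:strip}
For fixed $\eps$ we have $\limsup_R R^{-1}\Var\CN(1_{R\Omega}-h^\eps)\le C\eps$, where $C$ does not depend on $\eps$.
\end{prop}

\begin{prop}\label{prop:clt}
Let $\phi\in C_c^\infty(\C)$ be real and radial, and let $f$ be a weight of size $W$. If $\Var X(\phi,f)\gg W$, then the standardization of $X(\phi,f)$ converges in distribution to $\mathbf N(0,1)$.
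\end{prop}

Proposition \ref{prop:two} is proved in Section \ref{sec:edge}, Propositions \ref{prop:var} and \ref{prop:strip} in Section \ref{sec:var}, and Proposition \ref{prop:clt} in Section \ref{sec:clt}. The theorems and the corollary follow in Section \ref{sec:end}.

\medskip\noindent\textbf{Notations.} The symbols $O(\cdot)$, $\ll$, $\asymp$ and the positive constants $c,C$ may depend on the law of $\xi$ and on the fixed data $\Omega,h,\phi,A$. Integrals over $\C$ are with respect to area. For a random variable, $\|\cdot\|_p$ is the $L^p$ norm. Since $\xi_G$ satisfies (C) with $\kappa=0$, every estimate also applies to the Gaussian series.

\section{Small ball probability}\label{sec:ball}

We first need a crude bound that holds at every point. The use of a lacunary subsequence is taken from Tao and Vu \cite{TV}.

\begin{lemma}\label{lem:log}
For $z\ne0$ and $t\ge1$,
\[
\P\big(U(z)\le-t(1+|\log|z||)\big)\ll e^{-c\sqrt t}.
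\]
Consequently, for every $p\ge1$,
\[
\|U(z)\|_p\ll_p1+|\log|z||,\qquad\|\CN(B(z,1))\|_p\ll_p\log(2+|z|).
\]
\end{lemma}

\begin{proof}
Choose two points of the support of $\xi$, at distance $d>0$. The discs of radius $d/4$ around them each have probability at least some $q>0$. So $\xi_k$ can be sampled as follows. With probability $2q$, draw one point from each disc and select one of the two by a fair coin. Otherwise, draw from the remaining part of the law.

Suppose that $|e_{k_{j+1}}(z)|\le|e_{k_j}(z)|/8$ for $1\le j<n$. Condition on everything except the coins at $k_1,\dots,k_n$. Two different outcomes of these coins give values of $S(z)$ at distance at least $(\frac12-\frac3{14})d|e_{k_n}(z)|>\frac d4|e_{k_n}(z)|$. Hence at most one outcome has $|S(z)|\le d|e_{k_n}(z)|/8$, and
\[
\P\big(|S(z)|\le d|e_{k_n}(z)|/8\big)\le(1-q)^n .
\]

Let $r=|z|$, so that $|e_{k+1}/e_k|=r/\sqrt{k+1}$. If $r\ge1$, take $k_j=\lceil r^2\rceil+3j\lceil r\rceil$. The successive ratios are at most $(1+3/r)^{-3r/2}\le1/8$, and $|e_{k_n}|\gg r^{-1/2}e^{-Cn^2}$. If $r<1$, take $k_j=3j$. The ratios are again at most $1/8$, and $|e_{k_n}|\gg r^{3n}e^{-Cn^2}$. Choosing $n\asymp\sqrt t$ proves the tail bound.

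The upper tail of $U$ is controlled by $\E|S|^2=1$, which gives the bound on $\|U(z)\|_p$. For the last bound, apply \eqref{eq:PL} to a smooth bump that majorizes $1_{B(z,1)}$.
\end{proof}

For admissible $\phi$ and small $\delta$, let $\phi_\delta$ be $\phi$ times a standard radial cutoff that equals $1$ on $2\delta\le|x|\le1/\delta$ and vanishes outside $\delta\le|x|\le2/\delta$. By H\"older's inequality, Lemma \ref{lem:log}, \eqref{eq:ball} and $\E|S|^2=1$,
\begin{equation}\label{eq:trunc}
\|(\phi-\phi_\delta)(S(z))\|_2\ll_A\delta^{1/2}\log|z|\qquad(z\in\CG,\ \delta\ge|z|^{-A}).
\end{equation}

The next lemma shows that zeros are unlikely to be very near the boundary.

\begin{lemma}\label{lem:thin}
Let $R\ge1$, $B(x,1)\subset\CG$ and $|x|^{-A}\le\eta\le1$. Let $Z$ be the number of zeros of $F$ in $B(x,1)$ that lie within $\eta$ of $\partial(R\Omega)$. Then $\|Z\|_2\ll_A\eta^{1/8}\log|x|$.
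\end{lemma}

\begin{proof}
The function $\tilde F(y)=F(x+y)e^{-\bar xy-|x|^2/2}$ is entire, and $|\tilde F(y)|=|S(x+y)|e^{|y|^2/2}$. By Cauchy's estimate, $D=\max_{|y|\le1}|\tilde F'(y)|\ll\int_{B(x,2)}|S|$. Hence $\E D^2\ll1$.

Cover the set in question by $O(1/\eta)$ discs $B(z_j,\eta)$ with $z_j\in B(x,1)$. If $Z>0$, then $|S(z_j)|\le D\eta$ for some $j$. By \eqref{eq:ball},
\[
\P(Z>0)\ll\P(D>\eta^{-1/4})+\eta^{-1}\eta^{3/2}\ll\eta^{1/2}.
\]
Now use $\|Z\|_2\le\|Z\|_4\,\P(Z>0)^{1/4}$ and Lemma \ref{lem:log}.
\end{proof}

\section{Edgeworth expansion involving Poisson weights}\label{sec:edge}

The expansion takes a simple form because all its oscillating terms are negligible.

\begin{lemma}\label{lem:osc}
Let $(z,w)$ be close, let $a,b\ge0$ be fixed integers with $a+b\ge1$, and suppose that $\dist(\alpha,2\pi\Z)\ge r^{-1+3\tau}$. Then for every $A$,
\[
\sum_k|e_k(z)|^a|e_k(w)|^be^{ik\alpha}=O(r^{-A}).
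\]
\end{lemma}

\begin{proof}
Let $c_k=|e_k(z)|^a|e_k(w)|^b\le1$. Then $c_k=e^{\Lambda(k)}$, where
\[
\Lambda(x)=\text{const}+x(a\log|z|+b\log|w|)-\tfrac{a+b}2\log\Gamma(x+1).
\]
On the window $|x-r^2|\le11r^{1+\tau}$ we have $\Lambda'=O(r^{-1+\tau})$, and $\Lambda^{(j)}=O(r^{-2(j-1)})=O(r^{-j})$ for $j\ge2$. So the $N$th differences of $c_k$ are $O(r^{(-1+\tau)N})$ when $|k-r^2|\le10r^{1+\tau}$. By \eqref{eq:w}, the remaining $N$th differences have total size $O(e^{-cr^{2\tau}})$. Summing by parts $N$ times bounds the sum by $O(r^{1+\tau-2\tau N})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:two}]
(a) Say $|w|\le|z|$, and take $\delta=e^{-r^\tau}$. By Lemma \ref{lem:log} and H\"older's inequality, replacing $\phi$ by $\phi_\delta$ changes the covariance by $O(r^{-A})$. Let $k_*=(|z|+|w|)^2/4$. Delete the terms $k\le k_*$ from $S(z)$ and the terms $k>k_*$ from $S(w)$. By \eqref{eq:w}, the deleted parts have $L^2$ norm $O(e^{-cr^{2\tau}})$, while $\|\phi_\delta\|_{C^1}\ll e^{2r^\tau}$. The two remaining sums are independent, and (a) follows.

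(b) Take $\delta=r^{-1/12}$. By \eqref{eq:trunc}, replacing $\phi$ by $\phi_\delta$ costs $O(r^{-1/24}\log^2r)$. Let $\Psi$ be $\phi_\delta\otimes\phi_\delta$, $\phi_\delta\otimes1$ or $1\otimes\phi_\delta$, so that $\|\Psi\|_{C^3}\ll\delta^{-4}$. Replace the $\xi_k$, one at a time, by Gaussian variables with the same second moments. By Lindeberg's argument, $\E\Psi(S(z),S(w))$ changes by
\[
O\Big(\delta^{-4}\sum_k\big(|e_k(z)|^3+|e_k(w)|^3\big)\Big)=O(r^{-1/6}).
\]
In case (C) this finishes the proof. In case (R), \eqref{eq:cov} and the definition of $\CG$ show that the covariance matrix of the resulting Gaussian vector differs from that of $(S_G(z),S_G(w))$ by $O(e^{-cr^{6\tau}})$. Gaussian interpolation bounds the difference of the two expectations by $\|\Psi\|_{C^2}$ times this quantity.

(c) Put $A'=20A$ and $\ell=\lceil10A'\rceil$.

\textbf{Step 1: small frequencies.} Let $|u|+|v|\le r^{2\tau}$ and $t_k=ue_k(z)+ve_k(w)$, so that $|t_k|\ll r^{2\tau-1/2}$. Let $\kappa_{j,j'}$ be the joint cumulant of $j$ copies of $\xi$ and $j'$ copies of $\bar\xi$. Then $\kappa_{1,1}=1$ and $\kappa_{2,2}=\kappa$. Since $\sum_k|t_k|^{\ell+1}\ll r^{-A'}$, Taylor's formula gives
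\[
\log\chi_{z,w}(u,v)=\sum_{2\le j+j'\le\ell}\frac{(i/2)^{j+j'}\kappa_{j,j'}}{j!\,j'!}\sum_kt_k^j\,\bar t_k^{\,j'}+O(r^{-A'}).
\]
Expand $t_k^j\bar t_k^{\,j'}$ into multiples of $e_k(z)^a\overline{e_k(z)}^{a'}e_k(w)^b\overline{e_k(w)}^{b'}$. By nonresonance and Lemma \ref{lem:osc}, the sum over $k$ is negligible unless $a=a'$ and $b=b'$. Writing $m_{a,b}=\sum_kp_k(z)^ap_k(w)^b$, we obtain
\begin{gather*}
\log\chi_{z,w}(u,v)=-\frac{|u|^2+|v|^2}4+L+O(r^{-A'}),\\
L=\sum_{2\le a+b\le\ell/2}\frac{(-1/4)^{a+b}\kappa_{a+b,a+b}}{(a!\,b!)^2}\,m_{a,b}\,|u|^{2a}|v|^{2b}.
\end{gather*}
By \eqref{eq:w}, $m_{a,b}=O(r^{1-a-b})$ at close pairs. The same bound holds after applying $\nabla$ or $\Delta$ in $z$, in $w$, or in both. In particular, each term of $L$ is $O(r^{-1+8\tau})$.

Write $L=L'+L''$, where $L''$ collects the terms with $ab\ne0$. Setting $u=0$ or $v=0$ gives the expansions of $\chi_w$ and $\chi_z$. Hence
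\[
\chi_{z,w}(u,v)-\chi_z(u)\chi_w(v)=e^{-(|u|^2+|v|^2)/4}\,e^{L'}(e^{L''}-1)+O(r^{-A'}).
\]
Replacing $e^{L'}$ and $e^{L''}$ by their Taylor polynomials of degree $\ell$ gives
\begin{equation}\label{eq:edge}
\chi_{z,w}(u,v)-\chi_z(u)\chi_w(v)=e^{-(|u|^2+|v|^2)/4}\sum_{a,b\ge1}q_{a,b}(z,w)|u|^{2a}|v|^{2b}+O(r^{-A'}),
\end{equation}
where the sum is finite and $q_{1,1}=\kappa m/16$. Every other $q_{a,b}$ is a linear combination of single terms $m_{a,b}$ with $a+b\ge3$ and of products of at least two of the functions $m_{a',b'}$ with $a'+b'\ge2$. Therefore
\begin{equation}\label{eq:q}
|q_{a,b}|+|\Delta_z\Delta_wq_{a,b}|\ll r^{-2}\qquad((a,b)\ne(1,1)).
\end{equation}

\textbf{Step 2: large frequencies.} For $r^{2\tau}\le|u|+|v|\le r^{A'}$, the left side of \eqref{eq:edge} is $O(r^{-A'})$ by Theorem \ref{thm:fourier}. So is the main term on the right. Thus \eqref{eq:edge} holds whenever $|u|+|v|\le r^{A'}$.

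\textbf{Step 3: Fourier inversion.} Take $\delta=r^{-3A}$. By \eqref{eq:trunc}, we may replace $\phi$ by $\phi_\delta$ at a cost $O(r^{-A})$. Write $\phi_\delta(x)=\int\hat\phi_\delta(u)e^{i\Re(ux)}du$. Then $|\hat\phi_\delta(u)|\ll\delta^{-3}(1+|u|)^{-3}$.

The covariance for $\phi_\delta$ is the integral of the left side of \eqref{eq:edge} against $\hat\phi_\delta(u)\hat\phi_\delta(v)$. The error term in \eqref{eq:edge} and the region $|u|+|v|>r^{A'}$ together contribute $O(\delta^{-6}r^{-A'})=O(r^{-A})$. With $\mathbf g(x)=\pi^{-1}e^{-|x|^2}$,
\[
\int\hat\phi_\delta(u)|u|^{2a}e^{-|u|^2/4}du=\int\phi_\delta\,(-\Delta)^a\mathbf g=\lambda_a+O(\delta),\qquad\lambda_a:=\int\phi\,(-\Delta)^a\mathbf g .
\]
Hence $\CC_\phi=\sum q_{a,b}\lambda_a\lambda_b+O(r^{-A})$. Since $\Delta\mathbf g=4(|x|^2-1)\mathbf g$, we have $\lambda_1=-4\lambda(\phi)$. So the term $(1,1)$ equals $\kappa\lambda(\phi)^2m$. Let $E$ be the sum of the other terms, and apply \eqref{eq:q}.
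\end{proof}

\section{Proof of Propositions \ref{prop:var} and \ref{prop:strip}: comparison of variances}\label{sec:var}

In this section $A=2000$ and $\ell=\ell(A)$. Fix a smooth $\psi\ge0$ supported in $B(0,1)$, with $\psi(\bar z)=\psi(z)$, whose translates $\psi_x$, $x\in\Z[i]$, sum to $1$. Given a weight $f$ of size $W$, let $I$ be the set of $x$ for which $B(x,1)$ meets the support of $f$. Then $|I|\ll W$.

Call $x\in I$ \emph{bad} if $|x|<R^{1/10}$ or if, in case (R), $|\Im x|<R^{4\tau}$. Let $I^+$ be the set of the other points in case (C), and of the other points in the upper half-plane in case (R). For large $R$ we have $B(x,1)\subset\CG$ for all $x\in I^+$. Put $f^+=\sum_{x\in I^+}f\psi_x$, and define $f^{\rm bad}$ likewise.

For lattice points $x,y$ with $r=\max(|x|,|y|)$, we call the pair
\begin{itemize}
\item \emph{separated} if $\big||x|-|y|\big|\ge r^\tau$;
\item \emph{resonant} if it is not separated and $\dist(j\arg x+j'\arg y,2\pi\Z)\le2r^{-1+3\tau}$ for some $(j,j')\ne(0,0)$ with $|j|,|j'|\le\ell$;
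\item \emph{generic} otherwise.
\end{itemize}
For $x,y\in I^+$, parts (a), (b) and (c) of Proposition \ref{prop:two} apply throughout $B(x,1)\times B(y,1)$ in these three cases, respectively. By \eqref{eq:w}, $|m|+|\Delta_z\Delta_wm|$ is $O(1/r)$ on this set, and it is $O(r^{-A})$ if the pair is separated.

\begin{lemma}\label{lem:sum}
Suppose that $\CE_{xy}$ is $O(r^{-50})$ for separated pairs, $O(r^{-1/500})$ for resonant pairs, and $O(r^{-2})$ for generic pairs. Then $\sum_{x,y\in I^+}|\CE_{xy}|=o(W)$.
\end{lemma}

\begin{proof}
The separated pairs contribute $O(R^4R^{-5})$. Each $x$ belongs to $O(|x|^{1+\tau})$ other pairs. Given $x$, a resonance with $j'\ne0$ confines $y$ to $O(1)$ regions of radial width $O(|x|^\tau)$ and length $O(|x|^{3\tau})$. This leaves $O(|x|^{4\tau})$ choices. If $j'=0$, then $j\ne0$, and we exchange the roles of $x$ and $y$. The total is therefore
\[
\ll R^{-1}+\sum_{x\in I^+}\big(|x|^{\tau-1}+|x|^{4\tau-1/500}\big)=o(W).\qedhere
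\]
\end{proof}

By \eqref{eq:cov} and Gebelein's maximal correlation inequality for Gaussian vectors,
\begin{equation}\label{eq:geb}
|\CC_\phi^G(z,w)|\le e^{-|z-w|^2/2}\,\E\phi(\xi_G)^2,\qquad\Var X_G(\phi,f)\le2\pi\|f\|_2^2\,\E\phi(\xi_G)^2 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:var}]
Consider the three quadratic forms
\[
V(f)=\Var X(\phi,f),\qquad V_G(f)=\Var X_G(\phi,f),\qquad D(f)=\sum_k\Big(\int fp_k\Big)^2 .
\]
By \eqref{eq:geb} and \eqref{eq:schur}, $V_G(f)$ and $D(f)$ are $O(W)$, while $V_G(f^{\rm bad})$ and $D(f^{\rm bad})$ are $o(W)$.

We check that $V(f^{\rm bad})=o(W)$ as well. By Lemma \ref{lem:log}, the points with $|x|<R^{1/10}$ contribute $O(R^{1/5}\log R)$ to the $L^2$ norm of $X$, and any other point contributes $O(\log R)$. If $W=R$, transversality leaves only $O(R^{4\tau})$ other bad points. If $W=R^2$, there are $O(R^{1+4\tau})$ of them, and each is separated from all but $O(R^{5\tau})$ of the rest. By Proposition \ref{prop:two}(a), their sum then has variance $O(R^{1+9\tau}\log^2R)$.

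By the triangle inequality for the associated seminorms, it suffices to prove the formula for $f-f^{\rm bad}$. In case (C) this function is $f^+$. In case (R) it is the sum of $f^+$ and its reflection. Since $S(\bar z)=\overline{S(z)}$ in that case, the three forms take the values $4V(f^+)$, $2V_G(f^+)+o(1)$ and $4D(f^+)$; the second value uses \eqref{eq:geb}. So in both cases it remains to show that
\[
V(f^+)-V_G(f^+)-\kappa\lambda(\phi)^2D(f^+)=o(W).
\]
The left side equals $\sum_{x,y\in I^+}\CE_{xy}$, where
\[
\CE_{xy}=\iint(f\psi_x)(z)\,(f\psi_y)(w)\,\big(\CC_\phi-\CC_\phi^G-\kappa\lambda(\phi)^2m\big)(z,w)\,dz\,dw .
\]
Proposition \ref{prop:two}, applied to both $\xi$ and $\xi_G$, verifies the hypotheses of Lemma \ref{lem:sum}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:strip}]
The function $g=1_{R\Omega}-h^\eps$ is a weight of size $R$, and $\|g\|_2^2\le C\eps R$. Lemma \ref{lem:log} and the count of bad points above give $\|\CN(g^{\rm bad})\|_2\ll R^{1/5}\log R$. Also $\CN(g-g^{\rm bad})=\nu\,\CN(g^+)$. Put
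\begin{equation}\label{eq:D}
\CD(b)=\frac1{16\pi^2}\sum_k\Big(\int b\,\Delta p_k\Big)^2,\qquad\text{so that}\quad\CD(b)\le C\|b\|_2^2
\end{equation}
by \eqref{eq:w} and \eqref{eq:schur}. In view of \eqref{eq:D} and the first assertion of Theorem \ref{thm:gauss}, it is enough to prove that
\[
\Var\CN(g^+)-\Var\CN_G(g^+)-\kappa\CD(g^+)=o(R).
\]
With $g_x=g\psi_x$, the left side is the sum over $x,y\in I^+$ of
\begin{multline*}
\CE_{xy}=\Cov(\CN(g_x),\CN(g_y))-\Cov(\CN_G(g_x),\CN_G(g_y))\\
-\frac\kappa{16\pi^2}\iint g_x(z)g_y(w)\,\Delta_z\Delta_wm\,dz\,dw .
\end{multline*}

For $\eta\le\eps$ let $g_x^\eta=(h^\eta-h^\eps)\psi_x$. This function is smooth and bounded by $1$, and $\|\Delta g_x^\eta\|_1\ll\eta^{-1}$. It agrees with $g_x$ outside the $\eta$-neighborhood of $\partial(R\Omega)$. We will take $\eta$ to be a fixed negative power of $r$. Since $|x|,|y|\gg r^{1/10}$, Lemma \ref{lem:thin} then applies at both points. Together with Lemma \ref{lem:log} and \eqref{eq:PL}, it gives
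\[
\Cov(\CN(g_x),\CN(g_y))=\frac1{4\pi^2}\iint\Delta g_x^\eta(z)\,\Delta g_y^\eta(w)\,\CC_{\log}(z,w)\,dz\,dw+O(\eta^{1/8}\log^2r),
\]
and the same formula holds for the Gaussian series. We treat the three kinds of pairs in turn.

For a separated pair take $\eta=r^{-800}$. Proposition \ref{prop:two}(a) gives $\CE_{xy}=O(r^{-50})$.

For a resonant pair take $\eta=r^{-1/60}$. Part (b) gives
\[
\CE_{xy}\ll\eta^{-2}r^{-1/25}+\eta^{1/8}\log^2r+r^{-1}\ll r^{-1/500}.
\]

For a generic pair take $\eta=r^{-800}$ and insert part (c). Its remainder contributes $O(\eta^{-2}r^{-A})=O(r^{-400})$. In the other terms, move both Laplacians onto $\kappa m/4+E$. The function $E$ contributes $O(r^{-2})$. Replacing $g_x^\eta,g_y^\eta$ by $g_x,g_y$ costs $O(\eta)$, and the term with $m$ then cancels the last term of $\CE_{xy}$. The Gaussian covariance is $O(r^{-2})$ by the same computation. So $\CE_{xy}=O(r^{-2})$.

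Lemma \ref{lem:sum} completes the proof.
\end{proof}

\section{Proof of Proposition \ref{prop:clt}: asymptotic normality}\label{sec:clt}

Since $\phi$ is Lipschitz, \eqref{eq:w} lets us truncate $S$ to its first $K\asymp R^2$ terms, at a cost $o(1)$ in $L^2$. We regard $X=X(\phi,f)$ as a function of $\boldsymbol\xi=(\xi_k)_{k<K}$, and write $\sigma^2=\Var X\gg W$.

Let $\boldsymbol\xi'$ be an independent copy of $\boldsymbol\xi$. For a set $B$ of indices, let $\boldsymbol\xi^B$ be $\boldsymbol\xi$ with the coordinates in $B$ taken from $\boldsymbol\xi'$. Put
\[
a_j=X(\boldsymbol\xi^{\{j\}})-X(\boldsymbol\xi),\qquad a_j^B=X(\boldsymbol\xi^{B\cup\{j\}})-X(\boldsymbol\xi^B),\qquad T_B=\sum_{j\notin B}a_ja_j^B .
\]
Let $T=\frac12\sum_{|B|<K}T_B\big/\big(\binom K{|B|}(K-|B|)\big)$. Chatterjee \cite[Theorem 2.2]{Ch} proved that the Wasserstein distance from $(X-\E X)/\sigma$ to $\mathbf N(0,1)$ is at most
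\begin{equation}\label{eq:chat}
\frac{\sqrt{\Var T}}{\sigma^2}+\frac1{2\sigma^3}\sum_j\E|a_j|^3 .
\end{equation}
The coefficients in $T$ sum to $O(\log K)$, so $\sqrt{\Var T}\ll\log K\cdot\max_B\sqrt{\Var T_B}$.

We also use the $L^p$ Efron--Stein inequality \cite{BBLM}. If $Y$ is a function of independent variables and $Y^{(j)}$ is obtained by resampling the $j$th one, then for $p\ge2$
\begin{equation}\label{eq:ES}
\|Y-\E Y\|_p\ll_p\Big\|\Big(\sum_j|Y-Y^{(j)}|^2\Big)^{1/2}\Big\|_p .
\end{equation}
Put $w_l=\int|f|\omega_l$. By \eqref{eq:w}, $w_l\ll1$ and $\sum_lw_l\ll W$.

\textbf{Step 1: deterministic bounds.} In this step $S$ is any measurable function, and $s_j,t_l$ are complex numbers of modulus at most $M$, where $M\ge1$. Suppose that the first two derivatives of $x\mapsto\Psi_z(x)$ are bounded by $b(z)$. Then
\begin{equation}\label{eq:grad}
\sum_j\Big|\int\big[\Psi_z(S+s_je_j)-\Psi_z(S)\big]dz\Big|^2\ll M^4\|b\|_2^2 .
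\end{equation}
Indeed, the $j$th integral equals
\[
s_j\int\partial\Psi_z(S)e_j+\bar s_j\int\bar\partial\Psi_z(S)\bar e_j+O\Big(M^2\int bp_j\Big),
\]
and we apply Bessel's inequality and \eqref{eq:schur}.

Next define the matrix of second differences
\[
H_{jl}=\int f\,\big[\phi(S+s_je_j+t_le_l)-\phi(S+s_je_j)-\phi(S+t_le_l)+\phi(S)\big].
\]
We claim that
\begin{equation}\label{eq:hess}
\sum_jH_{jl}^2\ll M^6w_l,\qquad\|H\|_{\rm op}\ll M^4 .
\end{equation}
The first bound is \eqref{eq:grad} with $\Psi_z(x)=f(z)[\phi(x+t_le_l(z))-\phi(x)]$. For the second, put $\alpha_j=s_je_j$ and $\gamma_l=t_le_l$. The bracket in $H_{jl}$ equals
\[
D^2\phi(S)[\alpha_j,\gamma_l]+\tfrac12D^3\phi(S)[\alpha_j,\alpha_j,\gamma_l]+\tfrac12D^3\phi(S)[\alpha_j,\gamma_l,\gamma_l]+O(M^4\omega_j\omega_l),
\]
because $|e_j|^3|e_l|+|e_j||e_l|^3\ll\omega_j\omega_l$ by \eqref{eq:w}. For a real unit vector $y$, orthogonality and \eqref{eq:schur} give
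\[
\Big\|\sum y_j\alpha_j\Big\|_2\ll M,\qquad\Big\|\sum|y_j||\alpha_j|^2\Big\|_2\ll M^2,\qquad\Big\|\sum|y_j|\omega_j\Big\|_2\ll1,
\]
and likewise for $\gamma_l$. Testing $H$ against two real unit vectors and applying the Cauchy--Schwarz inequality to each of the four terms proves the claim.

\textbf{Step 2: first differences.} From now on $M$ is $1$ plus twice the largest modulus of a coordinate in the (at most four) copies of $\boldsymbol\xi$ in use. Since all moments are finite, $\|M\|_p\le R^{o(1)}$ for every $p$.

Let $Y_l=\int f\,\partial\phi(S)e_l$. By Taylor's formula, $|a_l|\ll M|Y_l|+M^2w_l$. By \eqref{eq:ES} and \eqref{eq:grad},
\[
\|Y_l-\E Y_l\|_8\le R^{o(1)}\|fe_l\|_2\le R^{o(1)}w_l^{1/2}.
\]
The function $\partial\phi$ is odd, so its mean vanishes under every centered Gaussian law. Lindeberg's argument therefore gives $\E\,\partial\phi(S(z))\ll\sum_k|e_k(z)|^3\ll(1+|z|)^{-1/2}$. By \eqref{eq:w}, $|\E Y_l|\ll w_l$. Hence
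\begin{equation}\label{eq:a}
\|a_l\|_4\le R^{o(1)}w_l^{1/2},\qquad\sum_l\E|a_l|^3\le R^{o(1)}W .
\end{equation}

\textbf{Step 3: the variance of $T_B$.} Resample the pair $(\xi_l,\xi_l')$. For $j\ne l$ with $j\notin B$, this changes $a_j$ by $H_{jl}$ and $a_j^B$ by $H'_{jl}$. Here $H$ and $H'$ are matrices as in Step 1, based at the series with coefficients $\boldsymbol\xi$ and $\boldsymbol\xi^B$, respectively. Set their diagonals and their rows in $B$ equal to zero, which preserves \eqref{eq:hess}. The change in $T_B$ is
\[
\sum_jH_{jl}a_j^B+\sum_jH'_{jl}a_j+\sum_jH_{jl}H'_{jl}+\delta_l,
\]
where $\delta_l$ is the change in $a_la_l^B$ if $l\notin B$, and $\delta_l=0$ otherwise.

By \eqref{eq:grad}, $\sum_ja_j^2+\sum_j(a_j^B)^2\ll M^4W$. So by \eqref{eq:hess}, the squares of each of the first three terms sum over $l$ to $O(M^{12}W)$. For $l\notin B$, the variable $a_l^B$ has the same law as $a_l$, so \eqref{eq:a} gives $\sum_l\E\delta_l^2\le R^{o(1)}W$. By \eqref{eq:ES} with $p=2$, we get $\Var T_B\le R^{o(1)}W$, uniformly in $B$.

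Thus \eqref{eq:chat} is at most $R^{o(1)}W^{-1/2}$. This tends to zero because $W\ge R$. \qed

\section{Completing the proofs}\label{sec:end}

The two limits are positive because $\kappa\ge-\nu$, the values $\zeta(3)$ and $\zeta(3/2)$ exceed $1$, and
\[
\|(\Delta h)_{\rm rad}\|_2\le\|\Delta h\|_2,\qquad\sum_\rho\rho\,j_\Omega(\rho)^2\le\frac{|\partial\Omega|}{2\pi}.
\]

\subsection{The variance in Theorem \ref{thm:smooth}}
Let $f=(\Delta h)(\cdot/R)$, a weight of size $R^2$. By \eqref{eq:PL} and Proposition \ref{prop:var},
\[
\Var\CN(h_R)=\nu\Var\CN_G(h_R)+\frac\kappa{16\pi^2R^4}\sum_k\Big(\int fp_k\Big)^2+o(R^{-2}).
\]
The probability density $p_k/\pi$ is radial, and by \eqref{eq:w} it has Gaussian decay away from $|z|=\sqrt k$. Hence
\[
\int fp_k=\pi(\Delta h)_{\rm rad}(\sqrt k/R)+o(1)
\]
uniformly in $k$, and the terms with $k\ge CR^2$ are negligible. The sum over $k$ is thus a Riemann sum, equal to $\pi R^2\|(\Delta h)_{\rm rad}\|_2^2+o(R^2)$. Theorem \ref{thm:gauss} gives the stated limit.

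\subsection{The variance in Theorem \ref{thm:main}}
We first evaluate $\CD(1_{R\Omega})$, defined in \eqref{eq:D}. Let $\mu$ be the image under $z\mapsto|z|$ of the signed measure $d\arg z/2\pi$ on $\partial\Omega\setminus\{0\}$. Its atoms are the numbers $j_\Omega(\rho)$. The length of $\partial\Omega\cap B(0,2t)$ is $O(t)$, so $|\mu|([t,2t])\ll1$ for all $t>0$. Hence $\int\sqrt\rho\,d|\mu|<\infty$.

Regard $p_k$ as a function of the radius $t$, so that $tp_k'(t)=2(k-t^2)p_k(t)$. The divergence theorem gives
\[
\int_{R\Omega}\Delta p_k=4\pi\int(k-R^2\rho^2)\,p_k(R\rho)\,d\mu(\rho).
\]
Therefore $\CD(1_{R\Omega})=\iint Q(R\rho,R\rho')\,d\mu(\rho)\,d\mu(\rho')$, where
\[
Q(s,t)=\sum_k(k-s^2)(k-t^2)p_k(s)p_k(t).
\]
We have $Q(t,t)\le t^2\max_kp_k(t)\ll t$, and so $|Q(s,t)|\ll\sqrt{st}$ by the Cauchy--Schwarz inequality. For $\rho\ne\rho'$, \eqref{eq:w} gives $Q(R\rho,R\rho')\to0$. On the diagonal, the local limit theorem for the Poisson law and \eqref{eq:w} give
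\[
Q(t,t)\sim\frac1{2\pi t^2}\int_\R x^2e^{-x^2/t^2}dx=\frac t{4\sqrt\pi}.
\]
By dominated convergence,
\begin{equation}\label{eq:Dlim}
\frac{\CD(1_{R\Omega})}R\to\frac1{4\sqrt\pi}\sum_\rho\rho\,j_\Omega(\rho)^2 .
\end{equation}

For fixed $\eps$, the function $f=\Delta h^\eps$ is a weight of size $R$. By \eqref{eq:PL} and Proposition \ref{prop:var},
\[
\Var\CN(h^\eps)=\nu\Var\CN_G(h^\eps)+\kappa\CD(h^\eps)+o(R).
\]
Each of the three quadratic forms in this identity is at most $C\eps R+o(R)$ at $1_{R\Omega}-h^\eps$. This follows from Proposition \ref{prop:strip}, Theorem \ref{thm:gauss} and \eqref{eq:D}. The two forms on the right are $O(R)$ at $1_{R\Omega}$. Letting $R\to\infty$ and then $\eps\to0$, we obtain
\[
\Var\CN(R\Omega)=\nu\Var\CN_G(R\Omega)+\kappa\CD(1_{R\Omega})+o(R).
\]
Theorem \ref{thm:gauss} and \eqref{eq:Dlim} now give the stated limit.

\subsection{The central limit theorems}
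Let $Y$ be $2\pi R^2\CN(h_R)$ or $2\pi\CN(R\Omega)$, with $W$ and $f$ as above. We have shown that $\Var Y/W$ has a positive limit. Let $\phi=\log|\cdot|$. By \eqref{eq:PL}, up to an additive constant,
\[
Y=X(\phi_\delta,f)+X(\phi-\phi_\delta,f)+2\pi\CN(1_{R\Omega}-h^\eps),
\]
where the last term is absent in the smooth case.

By Proposition \ref{prop:strip}, the last term has variance at most $C\eps W+o(W)$. The function $\phi-\phi_\delta$ is admissible. Apply Proposition \ref{prop:var} to it, and use \eqref{eq:geb}, \eqref{eq:schur} and the bound $\lambda(\phi-\phi_\delta)^2\le\E(\phi-\phi_\delta)(\xi_G)^2$. This gives
\[
\limsup_RW^{-1}\Var X(\phi-\phi_\delta,f)\le C_\eps\,\E(\phi-\phi_\delta)(\xi_G)^2,
\]
which tends to $0$ with $\delta$.

Choosing first $\eps$ and then $\delta$, we can therefore make $\limsup_RW^{-1}\Var(Y-X(\phi_\delta,f))$ as small as we like. Then $\Var X(\phi_\delta,f)\gg W$, and Proposition \ref{prop:clt} applies. So the standardization of $Y$ is approximated arbitrarily well in $L^2$ by asymptotically standard normal variables. This completes the proofs of Theorems \ref{thm:main} and \ref{thm:smooth}. \qed

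\subsection{Proof of Corollary \ref{cor:poly}}
Let $S_n$, $U_n$ and $\CN_n$ refer to the polynomial, and fix $\rho<1$. We claim that if $b$ is supported in $B(0,\rho R)$ and $\|b\|_{C^2}\le n^{O(1)}$, then for every $A$
\begin{equation}\label{eq:poly}
\|\CN_n(b)-\CN(b)\|_2=O(n^{-A}).
\end{equation}

The event $\CE=\{1/2\le\max_{k\le n}|\xi_k|\le n\}$ fails with probability $O(n^{-A})$. On $\CE$, the Mahler measure $\mathsf M$ of the polynomial satisfies $|\log\mathsf M|\ll n\log n$, since it is within a factor $2^n$ of the largest coefficient. If $z_j$ are the roots, then
\[
U_n(z)=\log\mathsf M-\frac{|z|^2}2+\sum_j\log\frac{|z-z_j|}{\max(1,|z_j|)} .
\]
So $\|U_n\|_{L^2(B(0,R))}\le n^C$ on $\CE$.

For $e^{-\sqrt n}\le|z|\le\rho R$ we have $\E|S(z)-S_n(z)|^2\le e^{-cn}$, by \eqref{eq:w}. Lemma \ref{lem:log} gives $\P(|S(z)|\le e^{-cn/8})=O(n^{-A})$. Hence $|U_n(z)-U(z)|\le e^{-cn/8}$ with probability $1-O(n^{-A})$. By the Cauchy--Schwarz inequality,
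\[
\E\,1_{\CE}\int_{B(0,\rho R)}|U_n-U|=O(n^{-A})
\]
for every $A$. Both $\CN_n(b)$ and $\CN(b)$ have $L^4$ norm $n^{O(1)}$. Thus \eqref{eq:PL} and interpolation give \eqref{eq:poly}, which settles the smooth case.

For a set $\Omega$, let $\eta=R^{-100}$. Choose a smooth $b$ with values in $[0,1]$ and $\|b\|_{C^2}\ll\eta^{-2}$ that equals $1$ within $\eta$ of $\partial(R\Omega)$ and vanishes beyond distance $2\eta$. Then
\[
|\CN_n(R\Omega)-\CN(R\Omega)|\le|(\CN_n-\CN)(h^\eta)|+|(\CN_n-\CN)(b)|+2\CN(b).
\]
Apply Lemma \ref{lem:thin} at the points of $I^+$, conjugation symmetry in case (R), and Lemma \ref{lem:log} at the bad points. This gives $\|\CN(b)\|_2\ll R^{1/5}\log R$. With \eqref{eq:poly}, the difference is $o(\sqrt R)$ in $L^2$, as required. \qed

\section{Characteristic functions, proof of Theorem \ref{thm:fourier}}\label{sec:fourier}

For $t\in\C$ let
\[
\mathsf q(t)=\E(\Re\,\xi t)^2=\tfrac12|t|^2+\tfrac\beta2\Re t^2 .
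\]
In both cases (C) and (R) we have $\E|\Re\,\xi t|^3\ll|t|\,\mathsf q(t)$. So there is $t_0>0$ such that
\begin{equation}\label{eq:one}
|\E e^{i\Re(\xi t)}|\le e^{-\mathsf q(t)/4}\qquad(|t|\le t_0).
\end{equation}
We look for a long interval of indices on which \eqref{eq:one} applies.

We begin with (ii). Let $\theta=\arg z$, $\theta'=\arg w$, and
\[
t_k=ue_k(z)+ve_k(w),\qquad b_k=|ue_k(z)|+|ve_k(w)| .
\]
On the window $|k-r^2|\le11r^{1+\tau}$, the ratios $|e_{k+1}(z)/e_k(z)|=|z|/\sqrt{k+1}$ are $1+O(r^{-1+\tau})$, and the same is true for $w$.

At one of the indices $\lfloor|z|^2\rfloor$ and $\lfloor|w|^2\rfloor$ we have $b_k\gg r^{2\tau-1/2}$, because $|u|+|v|\ge r^{2\tau}$. At $k=\lfloor r^2+10r^{1+\tau}\rfloor$ we have $b_k\ll r^Ae^{-cr^{2\tau}}$, by \eqref{eq:w}. Consecutive values of $b_k$ have ratio $1+o(1)$. So at some index $k_0$ in between, $b:=b_{k_0}\asymp r^{2\tau-1/2}$.

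Let $J$ consist of the $\lceil r^{1-2\tau}\rceil$ consecutive indices starting at $k_0$. On $J$ the moduli $|e_k(z)|$ and $|e_k(w)|$ vary by factors $1+O(r^{-\tau})$. Hence there are $u',v'$ with $|u'|+|v'|=b$ such that
\[
t_k=u'e^{ik\theta}+v'e^{ik\theta'}+O(br^{-\tau})\qquad(k\in J).
\]
In particular $|t_k|\le t_0$ on $J$. When we expand $\mathsf q(t_k)$, the oscillating terms have frequency $\theta-\theta'$ and, if $\beta=1$, also $2\theta$, $2\theta'$ and $\theta+\theta'$. By nonresonance, each of the corresponding geometric sums over $J$ is $O(r^{1-3\tau})=O(r^{-\tau}|J|)$. Therefore
\[
\sum_{k\in J}\mathsf q(t_k)=\tfrac12\big(|u'|^2+|v'|^2\big)|J|+O(r^{-\tau}b^2|J|)\gg b^2|J|\gg r^{2\tau}.
\]
Multiplying \eqref{eq:one} over $k\in J$ proves (ii).

For (i) with $|u|\ge r^{2\tau}$, repeat this argument with $w=z$ and $v=0$. The only oscillating term has frequency $2\theta$, and it occurs only in case (R). In that case $z\in\CG$ gives $\dist(2\theta,2\pi\Z)\ge2|\sin\theta|\ge2r^{-1+3\tau}$, as needed.

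Finally, if $|u|\le r^{2\tau}$, then \eqref{eq:one} applies to every $t_k=ue_k(z)$. By \eqref{eq:cov},
\[
\sum_k\mathsf q(t_k)\ge\tfrac12|u|^2\big(1-\beta e^{-2(\Im z)^2}\big)\ge\tfrac14|u|^2 .
\]
This completes the proof. \qed

\end{document}
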